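# The Banach–Mazur Radius of $\ell_p^n$ by Successive Projections

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Banach–Mazur distance measures how well one norm can be approximated by another after a linear change of coordinates. We study the largest distance from an $n$-dimensional real normed space to $\ell_p^n$. This quantity equals $\sqrt n$ for $p=2$, and it was recently shown to be $n^{2/3}$, up to logarithms, for $p=1$ and $p=\infty$. We determine it for all the remaining values of $p$. Up to constants depending only on $p$, it equals $n^{\frac12+\frac13|\frac1p-\frac12|}$. The upper bound is obtained by building coordinates with the Successive Projection Algorithm of separable matrix factorization. The lower bound is attained by a Gaussian polytope. One consequence is that $\ell_p^n$ is an asymptotic center of the Banach–Mazur compactum only for $p=2$.

## 1 Introduction

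Replacing a norm by a simpler one is a basic step in many geometric arguments. Its cost is the Banach–Mazur distance
$$d(X,Y)=\min\{\|Z\|\,\|Z^{-1}\|:\ Z:Y\to X \text{ is an isomorphism}\}.$$
The standard models are the spaces $\ell_p^n$, and the worst-case cost of using them is the *radius*
$$\mathcal R_p(n)=\max\{d(X,\ell_p^n):\ \dim X=n\}.$$
By duality, $\mathcal R_p=\mathcal R_q$ when $1/p+1/q=1$.

John's theorem [18] gives $\mathcal R_2(n)=\sqrt n$. No space has a radius of smaller order, since there are pairs of spaces at distance $cn$ [17]. Spaces with radius $O(\sqrt n)$ are called *asymptotic centers*.

The case $p\in\{1,\infty\}$ is Pełczyński's problem on the distance to the cube. Friedland, Naor and Youssef [14] recently proved that $\mathcal R_\infty(n)\le Cn^{2/3}$, and Friedland [13] matched this bound up to logarithms.

To our knowledge, the order of $\mathcal R_p(n)$ was not known for any other $p$. For $1<p<2$, the above results and the triangle inequality give
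$$\max\{c\sqrt n,\ n^{1/p-1/3-o(1)}\}\le \mathcal R_p(n)\le C\min\{n^{1/p},\ n^{5/3-1/p}\}.\tag{1}$$
For $6/5\le p<2$, these bounds do not even decide whether $\ell_p^n$ is an asymptotic center.

We prove that, for every fixed $1<p<\infty$,
$$\mathcal R_p(n)\asymp n^{\frac12+\frac13\left|\frac1p-\frac12\right|},$$
with no logarithmic factor. Both sides of (1) are improved by a power of $n$, as Table 1 illustrates.

*Table 1: Exponents of $n$.*

| $p$ | Lower bound in (1) | Upper bound in (1) | True value |
|---|---|---|---|
| $9/8$ or $9$ | $5/9$ | $7/9$ | $17/27$ |
| $4/3$ or $4$ | $1/2$ | $3/4$ | $7/12$ |
| $3/2$ or $3$ | $1/2$ | $2/3$ | $5/9$ |

Our starting point is the Successive Projection Algorithm (SPA) [1, 16], as applied to topic models by Klopp, Panov, Sigalla and Tsybakov [21]. One selects a point of maximal norm, projects it out, and repeats. The selected points then serve as a coordinate system. In [21], the points lie near a simplex and SPA finds its vertices.

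A general unit ball has no such vertices. However, the product of the norms selected by SPA is a determinant, and in a suitable basis all minors formed from points of the ball are at most one. So SPA approximates every coordinate projection of the ball by a subspace of small dimension. Using this at all scales, we split any space into a large block lying between $\ell_1$ and $\ell_2$ and a small block that is compared with $\ell_2$. The space $\ell_p^n$ has a matching splitting.

Section 2 fixes the notation and Section 3 describes the selection procedures. Section 4 states the results, Section 5 relates them to earlier work, and Section 6 concludes. The longer proofs are in the Appendix.

## 2 Notation

All spaces are real. Unless stated otherwise, $1<p<2$ is fixed and
$$\frac1q=1-\frac1p,\qquad \theta=\frac1p-\frac12=\frac12-\frac1q .$$
The letters $c,C$ denote positive constants that depend at most on $p$.

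For a matrix $M$, we write $\|M\|$ and $\|M\|_F$ for the spectral and Frobenius norms, and $M_S$ for the matrix of columns indexed by $S$. We set $\operatorname{vol}(M)=\det(M^{\mathsf T}M)^{1/2}$. The orthogonal projection on a subspace $E$ is $P_E$, and $\operatorname{dist}$ is the Euclidean distance. For $\tau\subseteq[n]$, the projection of $v$ on the coordinate subspace $\mathbb R^\tau$ is $v_\tau=P_\tau v$. The unit ball of $\ell_p^n$ is $B_p^n$.

We will use the standard inequality
$$\det(I+Q+Q')\le\det(I+Q)\det(I+Q'),\qquad Q,Q'\succeq0.\tag{2}$$

## 3 Successive Projections

We need SPA in its usual form and in a regularized form.

> **Algorithm 1 (SPA).** *Input:* a compact subset $\mathcal A$ of a Euclidean space and an integer $l\ge1$.
>
> For $t=1,\dots,l$, select a point $a_t\in\mathcal A$ farthest from $\operatorname{span}(a_1,\dots,a_{t-1})$.

> **Algorithm 2 (ridge SPA).** *Input:* a compact set $K\subset\mathbb R^n$ and a matrix $\Sigma\succeq0$.
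>
> 1. Start from a matrix $B$ with no columns.
> 2. Set $r_B(x)=\min_b\{\|b\|_2^2+(x-Bb)^{\mathsf T}\Sigma(x-Bb)\}$.
> 3. If $\max_{x\in K}r_B(x)\le7$, output $B$. Otherwise append a maximizer to $B$ and return to step 2.

**Lemma 1.** *(i) Suppose that any $l$ points of $\mathcal A$ have $\operatorname{vol}\le V^l$. Then every point of $\mathcal A$ is within distance $V$ of $\operatorname{span}(a_1,\dots,a_{l-1})$.*

*(ii) Each column appended by Algorithm 2 multiplies $\det(I+B^{\mathsf T}\Sigma B)$ by more than $8$.*

*Proof.* In (i), the $l$ selected distances are non-increasing and their product is at most $V^l$. Hence the last one is at most $V$.

In (ii), the determinant is the Gram determinant of the vectors $(\Sigma^{1/2}x_t,e_t)$, where the $x_t$ are the columns of $B$. Appending $x$ multiplies it by the squared distance from the new vector to the span of the old ones, which is $1+r_B(x)$. ∎

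Let $X$ be an $n$-dimensional space with unit ball $K$. Take as the canonical basis $n$ points of $K$ with maximal absolute determinant. Then $\|v\|_X\le\|v\|_1$ for all $v$. Replacing some of the basis vectors by other points of $K$ shows that
$$\text{every minor of a matrix with columns in }K\text{ has absolute value at most }1.\tag{3}$$
This property takes the place of the anchor assumption of [21]. It is inherited by all coordinate projections of $K$.

## 4 Main results

We first prove an upper bound valid for all spaces, and then show that a random space attains it.

### 4.1 Deterministic bounds

The two algorithms lead to the following splitting.

**Lemma 2.** *There is an absolute constant $C$ with the following property. For every $n$-dimensional normed space $X$ and every $1\le k\le n$, there is an isomorphism $Z:\mathbb R^{n-k}\oplus\mathbb R^k\to X$ such that, for all $(a,h)$,*
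$$C^{-1}\Big(\sqrt{k/n}\,\|a\|_2+\|h\|_2\Big)\le\|Z(a,h)\|_X\le C\Big(\|a\|_1+\sqrt k\,\|h\|_2\Big).$$

Identifying the second block with $k$ coordinates of $\ell_p^n$ would cost a factor $k^\theta$, which is too much. The next lemma provides a better block. It is an instance of the decomposition method of Johnson and Schechtman [19].

**Lemma 3.** *Let $k$ be a power of $2$ with $n^{2/q}\le k\le cn$, where $c$ is small enough. There is a $k$-dimensional space $E$ such that*
$$d(\ell_p^n,\ \ell_p^{n-k}\oplus_pE)\le C\qquad\text{and}\qquad d(E,\ell_2^k)\le C\sqrt k\,n^{-1/q}.$$

**Theorem 1 (Upper bound).** *Every $n$-dimensional normed space $X$ satisfies $d(X,\ell_p^n)\le Cn^{1/2+\theta/3}$.*

*Proof.* We may assume that $n$ is large. Let $k$ be the power of $2$ in $[n^{1-2\theta/3},2n^{1-2\theta/3})$. Since $2/q=1-2\theta$, Lemma 3 applies. Realize $E$ on $\mathbb R^k$ so that $\|h\|_2\le\|h\|_E\le C\sqrt k\,n^{-1/q}\|h\|_2$. The norm
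$$\|(a,h)\|_Y=n^{1/q}\|a\|_p+\sqrt k\,\|h\|_E$$
satisfies $d(Y,\ell_p^n)\le C$. As $\|a\|_1\le n^{1/q}\|a\|_p\le\sqrt n\,\|a\|_2$, Lemma 2 gives
$$c\,\|Z(a,h)\|_X\le\|(a,h)\|_Y\le C\Big(\frac n{\sqrt k}+\frac k{n^{1/q}}\Big)\|Z(a,h)\|_X .$$
Both terms in the parentheses are of order $n^{1/2+\theta/3}$. ∎

### 4.2 Lower bound with high probability

Let $N=2n$, and let $G$ be an $n\times N$ matrix with independent $\mathcal N(0,1/n)$ entries. Denote by $X_G$ the space with unit ball $GB_1^N$.

**Theorem 2 (Lower bound).** *For all $n$ large enough, with probability at least $1-e^{-cn}$,*
$$d(X_G,\ell_p^n)\ge c\,n^{1/2+\theta/3}.$$

The proof goes as follows. A good isomorphism can be written $Z=GA$, and its inverse is small. For a fixed $A$, the matrix $GA$ has many small singular values with overwhelming probability, which rules this out. To handle all $A$ at once, we round $A$ at random to a grid and show that rounding nearly preserves regularized determinants.

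Counting the rounded matrices would lose a logarithm. For $p>1$, however, the columns of $A$ are uniformly integrable with respect to a common measure. This lets us replace the count by a change of measure, which loses only a constant.

### 4.3 Order of the radius

Combining the two theorems with duality and John's theorem yields our main conclusion.

**Corollary 1.** *For every $1<p<\infty$ there are constants $c_p,C_p>0$ such that, for all $n\ge1$,*
$$c_p\,n^{\frac12+\frac13\left|\frac1p-\frac12\right|}\le\mathcal R_p(n)\le C_p\,n^{\frac12+\frac13\left|\frac1p-\frac12\right|}.$$
*In particular, the spaces $\ell_p^n$ form an asymptotic center if and only if $p=2$.*

**Remark 1.** The result can be written $\mathcal R_p(n)\asymp\sqrt n\;d(\ell_p^n,\ell_2^n)^{1/3}$. Passing through the Euclidean space gives the same upper bound with exponent $1$ in place of $1/3$.

## 5 Related Work

A recent survey of Banach–Mazur distances is [22]. For the cube, Bourgain and Szarek [3] proved the first upper bound $o(n)$. The exponent was then lowered to $7/8$ [28], $5/6$ [15, 30] and $2/3$ [14]. Szarek [27] obtained the lower bound $c\sqrt n\log n$. Up to logarithms, the lower exponent was raised to $5/9$ by Tikhomirov [29], and then to $4/7$ [11], $5/8$ (see [12] and the account in [13]) and $2/3$ [13]. The papers [13, 14] are the closest to ours. We do not use their results.

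Several ingredients of the upper bound have precedents:

- Selection by successive projections goes back to Dvoretzky and Rogers [8]. Its analysis through determinants is familiar for reduced bases [6].
- Property (3) comes from the classical construction of Auerbach bases.
- Comparing a general space with the sum of an $\ell_1$ block and a Euclidean block of proportional dimension is an idea of [3]. Lemma 2 gives the dependence on $k/n$ that we need.
- Repeated halving by the theorem of [23], with summable losses, appears in [25] and, for sampling recovery, in [7].

The lower bound uses Gluskin's random polytopes [17] and Szarek's idea [27] of exploiting small singular values. Sparsification of the coefficient matrix is used in [29, 11, 13], and the reduction to the lengths of the dual vectors appears in [13]. Our rounding is a form of Maurey's empirical method. Lemma 7 uses the exchange argument of optimal design [9]. The uniform integrability step is in the spirit of Rosenthal's change of density [26], and the change of measure follows the pattern of PAC-Bayesian bounds [24, 4].

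## 6 Conclusion

We have determined the order of the Banach–Mazur radius of $\ell_p^n$ for every $1<p<\infty$. Successive projections give coordinates of optimal order for all spaces. Gaussian polytopes and their polars are extremal up to constants. Our constants depend on $p$, so the result does not cover the regimes where $p$ tends to $1$, $2$ or $\infty$ with $n$.

## Appendix A. Tools

### A.1 Partitions of frames

**Proposition 1** ([23, Corollary 1.5]). *If $\sum_iu_iu_i^{\mathsf T}=I$ and $\|u_i\|_2\le\delta$ for all $i$, then the indices can be split into two classes, each satisfying $\|\sum u_iu_i^{\mathsf T}\|\le(2^{-1/2}+\delta)^2$.*

**Lemma 4.** *Let $0<\delta\le1/10$ and $|\tau|\le m$. Let $H\subseteq\mathbb R^\tau$ be a subspace with $\dim H\le\delta^4m$. There is $\tau'\subseteq\tau$ with $|\tau'|\le(1+\delta^2)m/2$ such that $\|v_{\tau'}\|_2^2\ge(\frac12-2\delta)\|v\|_2^2$ for all $v\in H$.*

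*Proof.* The vectors $u_i=P_He_i$ satisfy $\sum u_iu_i^{\mathsf T}=I_H$, and at most $\delta^2m$ of them are longer than $\delta$. Replace each long vector by $r$ copies of $u_i/\sqrt r$, with $r$ large, and apply Proposition 1. One class contains at least half of the indices of the short vectors. Delete these indices from $\tau$. They carry at most $(2^{-1/2}+\delta)^2\le\frac12+2\delta$ of the squared norm of any $v\in H$. ∎

### A.2 Euclidean subspaces

**Proposition 2** ([2, 10]). *For every $r\ge1$ there are $m\le Cr^{q/2}$ and an $r$-dimensional subspace $V\subseteq\mathbb R^m$ on which $\|v\|_q\le Cm^{-\theta}\|v\|_2$.*

By duality, $\|P_Vx\|_2\le Cm^{-\theta}\|x\|_p$ for all $x$. Since $\|v\|_p\le m^\theta\|v\|_2$, the subspace $V$ of $\ell_p^m$ is $C$-isomorphic to $\ell_2^r$ and $C$-complemented.

The row space and the kernel of $G$ are uniformly distributed $n$-dimensional subspaces of $\mathbb R^{2n}$. Kashin's theorem [20] and the bounds on extreme singular values [5, Theorem II.13] therefore give the following fact.

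**Proposition 3.** *For large $n$, with probability at least $1-e^{-cn}$,*
$$\|G\|\le3,\qquad \|G^{\mathsf T}f\|_1\ge c\sqrt n\,\|f\|_2\quad(f\in\mathbb R^n),\qquad \|v\|_1\ge c\sqrt n\,\|v\|_2\quad(v\in\ker G).\tag{4}$$

### A.3 Determinants of random perturbations

**Lemma 5.** *Let $\Xi$ be an $n\times n$ random matrix with independent centered columns, and set $v_{li}=\mathbb E\,\Xi_{li}^2$. Assume that $\sum_lv_{li}\le1/6$ for all $i$, and that $v_{li}\le\delta_l$ for all $l,i$. Then, for every $Q\succeq0$,*
$$\mathbb E\det\big((I+\Xi)(I+\Xi)^{\mathsf T}+Q\big)\le\exp\Big(e\operatorname{tr}Q+e\sum_l\delta_l\Big).$$

*Proof.* Apply the Cauchy–Binet formula to $[I+\Xi,\ Q^{1/2}]$, and expand each minor multilinearly in the columns of $I+\Xi$. Terms involving different sets of columns of $\Xi$ are orthogonal in $L_2$. Group the terms by the set $[n]\setminus S$ of columns taken from $I$. Applying Cauchy–Binet again, the expectation equals
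$$\sum_{S\subseteq[n]}\mathbb E\det\big(\Xi_{SS}\Xi_{SS}^{\mathsf T}+Q_{SS}\big),$$
where the double subscript denotes a principal submatrix.

For a random vector $\xi$ and a fixed $M\succ0$,
$$\mathbb E\det(M+\xi\xi^{\mathsf T})=\det M\,\big(1+\operatorname{tr}(M^{-1}\mathbb E\xi\xi^{\mathsf T})\big)\le\det(M+\mathbb E\xi\xi^{\mathsf T}).$$
The inequality extends to $M\succeq0$ by continuity. Use it for one column at a time, and then apply Hadamard's inequality. This bounds the expectation by
$$\sum_{S\subseteq[n]}\ \prod_{l\in S}\Big(Q_{ll}+\sum_{i\in S}v_{li}\Big).\tag{5}$$

Expand the products. In each term, every $l\in S$ is either a root, with weight $Q_{ll}$, or sends an arrow to some $i\in S$, with weight $v_{li}$. In each cycle, delete the arrow leaving its smallest vertex. This gives a rooted forest.

Given the forest, each root $l$ either was a root already or pointed into its own tree. If this tree has $t$ vertices, these possibilities have total weight at most $Q_{ll}+t\delta_l\le2^{t-1}(Q_{ll}+\delta_l)$. Hence (5) is at most $\Phi(y)$ with $y_l=Q_{ll}+\delta_l$, where
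$$\Phi(y)=\sum_{\text{rooted forests on subsets of }[n]}\ \ \prod_{\text{roots }l}y_l\prod_{\text{arrows }l\to i}2v_{li}.$$

Let $\Phi_d$ be the sum over forests with at most $d$ levels. We claim that $\Phi_d(y)\le\exp(e\|y\|_1)$ for all $y\ge0$. This holds for $\Phi_0=1$. Removing the set $S$ of roots, and using the induction hypothesis and $e/3<1$, we get
$$\Phi_{d+1}(y)\le\sum_S\Big(\prod_{i\in S}y_i\Big)\,\Phi_d\Big(\big(\textstyle\sum_{i\in S}2v_{li}\big)_l\Big)\le\sum_Se^{e|S|/3}\prod_{i\in S}y_i\le\exp(e\|y\|_1).$$
Since $\Phi=\Phi_n$, the lemma follows. ∎

## Appendix B. Proofs of the Main Results

### B.1 Proof of Lemma 2

We work in a basis satisfying (3).

**1. Selection of $k$ coordinates.** We construct a set $\tau$ with $|\tau|=k$ and a matrix $Q\succeq0$ such that
$$x^{\mathsf T}Qx\le1\quad(x\in K),\qquad \|v\|_2^2\le C\,\frac nk\big(\|v_\tau\|_2^2+v^{\mathsf T}Qv\big)\quad(v\in\mathbb R^n).\tag{6}$$

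Let $J$ be the integer with $2n/k\le2^J<4n/k$, and set
$$\delta_j=\tfrac1{10}\,2^{-(J-j)/8},\qquad m_j=2^{-j}n\prod_{i<j}(1+\delta_i^2).$$
The product is less than $2$, so $m_J\le k$. Start from $\tau_0=[n]$, and suppose that $\tau_j$ has been defined with $|\tau_j|\le m_j$ and $j<J$.

Put $l=\lfloor\delta_j^4m_j\rfloor+1$. By (3) and Cauchy–Binet, any $l$ points of $P_{\tau_j}K$ have
$$\operatorname{vol}^2\le\binom{|\tau_j|}{l}\le(e\delta_j^{-4})^l.$$
By Lemma 1(i), SPA returns a subspace $H_j\subseteq\mathbb R^{\tau_j}$ of dimension at most $\delta_j^4m_j$ such that
$$d_j(x):=\operatorname{dist}(x_{\tau_j},H_j)\le2\delta_j^{-2}=200\cdot2^{(J-j)/4}\qquad(x\in K).\tag{7}$$
Lemma 4 then gives $\tau_{j+1}\subseteq\tau_j$ with $|\tau_{j+1}|\le m_{j+1}$.

Set $\gamma_j=\sqrt2\,(1-4\delta_j)^{-1/2}<2$. For any $v\in\mathbb R^n$, splitting $v_{\tau_j}$ along $H_j$ and its orthogonal complement gives
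$$\|v_{\tau_j}\|_2\le\gamma_j\|v_{\tau_{j+1}}\|_2+3d_j(v).$$
Since $\sum_j\delta_j$ is bounded by an absolute constant, $\prod_{i<j}\gamma_i\le C2^{j/2}$. Iterating,
$$\|v\|_2\le C2^{J/2}\Big(\|v_{\tau_J}\|_2+\sum_{j<J}2^{-(J-j)/2}d_j(v)\Big).$$
By Cauchy–Schwarz, the square of the last sum is at most $C\sum_j2^{-3(J-j)/4}d_j(v)^2$. This is a quadratic form in $v$, and (7) shows that it is bounded on $K$ by an absolute constant. Normalizing it, and enlarging $\tau_J$ to a set $\tau$ of size $k$, gives (6).

**2. Selection of at most $k$ points.** Run Algorithm 2 on $K$ with $\Sigma=P_\tau+Q$. Suppose that $B$ has $t$ columns. The number $\det(I+B^{\mathsf T}P_\tau B)$ is the sum of the squares of all minors of a $k\times t$ matrix. Hence Lemma 1(ii),  (2), (3) and Hadamard's inequality yield
$$8^t\le\det(I+B^{\mathsf T}P_\tau B)\det(I+B^{\mathsf T}QB)\le\binom{k+t}t2^t\le2^{k+2t}.$$
The algorithm therefore stops with $t\le k$. For every $x\in K$ there is then $b\in\mathbb R^t$ with
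$$\|b\|_2^2+(x-Bb)^{\mathsf T}\Sigma(x-Bb)\le7.\tag{8}$$

**3. The isomorphism.** On $\mathbb R^t\oplus\mathbb R^\tau$, consider the Hilbert norm and the linear map
$$|(b,y)|^2=\|b\|_2^2+\|y\|_2^2+b^{\mathsf T}B^{\mathsf T}QBb,\qquad U(b,y)=Bb+y.$$
We have
$$\|U(b,y)\|_X\le\|b\|_1+\|y\|_1\le\sqrt{2k}\,|(b,y)|.$$
Let $\mathcal N=\ker(P_\tau U)$. Its orthogonal complement $\mathcal H$ for the norm $|\cdot|$ has dimension $k$, and we identify it isometrically with $\ell_2^k$. Define
$$Z(a,h)=a+Uh,\qquad a\in\mathbb R^{[n]\setminus\tau},\ h\in\mathcal H.$$
The upper estimate of the lemma follows.

If $(b,y)\in\mathcal N$, then $y=-(Bb)_\tau$, so (6) implies
$$\|U(b,y)\|_2\le\|Bb\|_2\le C\sqrt{n/k}\,|(b,y)|.\tag{9}$$
Given $x\in K$, take $b$ from (8) and put $y=(x-Bb)_\tau$. By (6) and (8),
$$|(b,y)|^2\le7+(1+\sqrt7)^2\le25,\qquad \|x-U(b,y)\|_2\le\|x-Bb\|_2\le C\sqrt{n/k}.$$
Write $(b,y)=h+h'$ with $h\in\mathcal H$ and $h'\in\mathcal N$. The vector $a=x-U(b,y)+Uh'$ vanishes on $\tau$, and $x=Z(a,h)$. Moreover $|h|\le5$, and $\|a\|_2\le C\sqrt{n/k}$ by (9). Thus $Z$ is onto, hence bijective, and the lower estimate holds. ∎

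### B.2 Proof of Lemma 3

All direct sums below are $\ell_p$-sums, and $\approx$ denotes isomorphism with a constant depending only on $p$.

For $2^j\le k$, let $E_j$ be the sum of $k/2^j$ copies of $\ell_2^{2^j}$. Then
$$E_0=\ell_p^k,\qquad d(E_j,E_{j+1})\le2^\theta,\qquad d(E_j,\ell_2^k)\le(k/2^j)^\theta.$$
Note that $q/2-1=q\theta$. Apply Proposition 2 to every Euclidean summand and sum a geometric series. We find that $E_0\oplus\dots\oplus E_{m-1}$ is $C$-isomorphic to a $C$-complemented subspace of an $\ell_p$ space of dimension at most $C_1k2^{mq\theta}$. The constants $C$ and $C_1\ge1$ do not depend on $m$.

Let $m\ge0$ be the largest integer with $C_1k2^{mq\theta}\le n/2$. It exists because $k\le cn$, and $2^m\le k$ because $n\le k^{1+q\theta}$. Hence $\ell_p^{n-k}\approx E_0\oplus\dots\oplus E_{m-1}\oplus Y$ for some space $Y$. Shifting the summands by one place gives
$$\ell_p^{n-k}\oplus E_m\approx E_0\oplus(E_1\oplus\dots\oplus E_m)\oplus Y\approx E_0\oplus(E_0\oplus\dots\oplus E_{m-1})\oplus Y\approx\ell_p^n .$$
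By maximality, $2^{m\theta}\ge c(n/k)^{1/q}$. Therefore $E=E_m$ satisfies $d(E,\ell_2^k)\le C\sqrt k\,n^{-1/q}$. ∎

### B.3 Proof of Theorem 2

Set $k=\lceil n^{1-2\theta/3}\rceil$ and $\beta=n^{1/q}$. For large $n$,
$$\beta^2n^2\le k^3\le2\beta^2n^2,\qquad k^2\ge n^{4/3},\qquad k=o(n).\tag{10}$$
We choose constants depending only on $p$ in the following order: $M\ge100$ large, $\Lambda\ge2$ large, and $\varepsilon\le1/18$ small. Then we take $n$ large. The constants $c,C$ do not depend on $M,\Lambda,\varepsilon$. The proof uses Lemmas 6 and 7 of Appendix C.

**1. An event of high probability.** Let $s\ge k^2/n$ be an integer and put $r=\lfloor n/4\rfloor$. Call $W\in\mathbb Z^{N\times n}$ *$s$-typical* if it has the following two properties.

- **(T1)** Let $E$ be spanned by columns of $W$, with $\dim E\ge n-2k$. Let $E'$ be spanned by $E$ and at most $k$ columns of $[W,I_N]$. Then $\|P_{(GE)^\perp}GP_{E'}\|_F^2\le Ms$.
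- **(T2)** If $s\le k$, then $\operatorname{vol}^2(GW_S)\ge8^{-r}\operatorname{vol}^2(W_S)$ whenever $|S|=r$.

Fix $W$. In (T1) there are at most $16^n$ pairs $(E,E')$. For each pair, condition on $GP_E$. Then $n\|P_{(GE)^\perp}GP_{E'}\|_F^2$ is a $\chi^2$ variable with at most $2k^2$ degrees of freedom. Since $\mathbb Ee^{\chi_d^2/4}=2^{d/2}$, property (T1) fails with probability at most $16^n2^{k^2}e^{-Mns/4}\le e^{-Mns/5}$.

In (T2), if $\operatorname{vol}(W_S)>0$, the ratio of the squared volumes is a product of independent variables $\chi_d^2/n$ with $n-r<d\le n$. For these $d$,
$$\mathbb E(\chi_d^2/n)^{-r}=n^r\prod_{i=1}^r(d-2i)^{-1}\le4^r.$$
By Markov's inequality, (T2) fails with probability at most $2^{n-r^2}$. Since (T2) is only required when $s\le k=o(n)$, the matrix $W$ is $s$-typical with probability at least $1-e^{-Mns/6}$.

Let $m=(m_1,\dots,m_N)$ be positive integers with sum at most $3N$. There are at most $2^{3N}$ such vectors. Put $\alpha_j=sm_j/N$ and define a probability measure on $\mathbb Z^{N\times n}$ by
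$$\nu_{s,m}(W)=\prod_{j,i}\frac1{1+2\alpha_j}\Big(\frac{\alpha_j}{1+\alpha_j}\Big)^{|W_{ji}|}.$$
Denote by $\mathcal B_s$ the set of matrices that are not $s$-typical. By Fubini's theorem, Markov's inequality and a union bound, with probability at least $1-e^{-n}$,
$$\nu_{s,m}(\mathcal B_s)\le e^{-Mns/12}\qquad\text{for all }s\ge k^2/n\text{ and all }m.\tag{11}$$
From now on, $G$ is fixed and satisfies (4) and (11).

**2. Normalization.** Let $Z:\ell_p^n\to X_G$ have norm $\beta$, and let its inverse have norm $D/\beta$. Write $Z=GA$, where the columns of $A=(a_{ji})$ satisfy $\|a_i\|_1\le\beta$. Let $f_i$ be the rows of $Z^{-1}$. By (4),
$$N(D/\beta)^p\ge\sum_j\|Z^{-1}Ge_j\|_p^p=\sum_i\|G^{\mathsf T}f_i\|_p^p\ge N^{1-p}\sum_i\big(c\sqrt n\,\|f_i\|_2\big)^p .$$
Thus $(n^{-1}\sum_i\|f_i\|_2^p)^{1/p}\le CD/\sqrt n$. We assume that
$$n^{-1}\sum_i\|f_i\|_2^p\le R^p,\qquad R:=\sqrt{\varepsilon n/k},\tag{12}$$
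and derive a contradiction. This will prove $D\ge c\sqrt\varepsilon\,n/\sqrt k$, which is the theorem.

Set $\rho_i=\max(1,\|f_i\|_2/R)^{1-p/2}$, $\bar A=A\operatorname{diag}(\rho)$ and $F=\operatorname{diag}(\rho)^{-1}Z^{-1}$. By (12),
$$FG\bar A=I,\qquad \sum_i\rho_i^2\le\sum_i\rho_i^{1/\theta}\le2n,\qquad \|F\|_F^2\le2\varepsilon n^2/k.\tag{13}$$
Define
$$\omega_{ji}=\frac{|a_{ji}|}{n\beta},\qquad \mu_j=\frac1N+\sum_i\omega_{ji},\qquad t_{ji}=\frac{|a_{ji}|}{\beta\mu_j}.\tag{14}$$
The weights $\omega_{ji}$ sum to at most $1$, and $\sum\omega_{ji}\rho_i^{1/\theta}\le2$. Lemma 6(ii) gives $\sum\omega_{ji}t_{ji}^{1/(4q)}\le C$. Since $\theta<1/2$, we can fix $\eta\in(0,1)$ with $(2+2\eta)\theta+4q\eta\le1$. Hölder's inequality then yields
$$\sum_{j,i}\omega_{ji}\,\rho_i^{2+2\eta}\,t_{ji}^\eta\le C.\tag{15}$$

**3. Random rounding.** Put $B=FG$. For $w>0$, let
$$\varphi(w)=\max_J\log\det(I+wB_JB_J^{\mathsf T}),$$
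where $J$ ranges over $k$-tuples from $[N]$, with repetitions allowed. Lemma 7 provides $0<w\le k/(\Lambda n)$ and a matrix $0\prec T\preceq I$ such that
$$\operatorname{rank}(I-T)\le k,\qquad \det T^{-2}=e^{\varphi(w)},\qquad \max_j\|TBe_j\|_2^2\le1/w.\tag{16}$$
Moreover, with $u=\Lambda^2w$, at least one of the following holds:
$$\text{(a) }\ \varphi(u)\ge\varphi(w)+\tfrac k2\log\Lambda,\qquad\qquad\text{(b) }\ w=k/(\Lambda n).$$
Set
$$s=\lceil6\beta^2/w\rceil,\qquad \kappa=Ms,\qquad \lambda=\frac{k^2}{2\varepsilon n^2}.$$
By (10), $ns\ge k^2$. Also, for $\varepsilon$ small enough,
$$u\kappa\le7\Lambda^2M\beta^2\le\lambda k.\tag{17}$$

Let $x_{ji}=s\rho_i^2a_{ji}/\beta$, so that $\sum|x_{ji}|\le2ns$. Draw independent $W_{ji}\in\{\lfloor x_{ji}\rfloor,\lceil x_{ji}\rceil\}$ with mean $x_{ji}$, and denote the law of $W$ by $\pi$. Put
$$\hat a_{ji}=\frac{\beta}{s\rho_i}W_{ji},\qquad \hat Z=G\hat A .$$
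Then $\mathbb E\hat A=\bar A$. Since $\operatorname{Var}W_{ji}\le\min(1,|x_{ji}|)$,
$$\sum_j\operatorname{Var}\hat a_{ji}\le\beta^2/s\le w/6,\qquad \operatorname{Var}\hat a_{ji}\le w^2.\tag{18}$$

**4. The rounded matrix is typical.** Take $m_j=\lceil N\mu_j\rceil$ and $\nu=\nu_{s,m}$. The sum $\sum_W\pi(W)^{1+\eta}\nu(W)^{-\eta}$ is a product over the entries. Consider one factor, and write $x=|x_{ji}|$ and $\alpha=\alpha_j$.

- If $x<1$, the factor is at most $(1+2\alpha)^\eta\big(1+x^{1+\eta}(1+1/\alpha)^\eta\big)$.
- If $x\ge1$, then $|W_{ji}|\le2x$, and the factor is at most $(1+2\alpha)^\eta(1+1/\alpha)^{2x\eta}$.

As $(1+1/\alpha)^\eta\le1+\alpha^{-\eta}$, both bounds are at most $\exp\big(2\alpha+x+2x(x/\alpha)^\eta\big)$. We have $\sum_j\alpha_j\le3s$, $|x_{ji}|=ns\rho_i^2\omega_{ji}$ and $|x_{ji}|/\alpha_j\le\rho_i^2t_{ji}$. By (15), the whole product is therefore at most $e^{Cns}$.

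Hölder's inequality and (11) now give
$$\pi(\mathcal B_s)^{1+\eta}\le\nu(\mathcal B_s)^\eta e^{Cns}\le e^{(C-\eta M/12)ns}.$$
We fix $M$ so large that this implies $\pi(\mathcal B_s)\le e^{-ns}$.

Next, $\mathbb E\exp|W_{ji}-x_{ji}|\le1+4|x_{ji}|$. Hence $\sum|W_{ji}-x_{ji}|\le9ns$ with probability at least $1-e^{-ns}$, and in that case $\|\hat A-\bar A\|_F^2\le9n\beta^2/s\le n$. Thus the event
$$\mathcal E=\{W\text{ is }s\text{-typical and }\|\hat A-\bar A\|_F^2\le n\}$$
has probability at least $1-2e^{-k^2}$.

**5. Expected determinants.** For $Q\succeq0$, write $\mathcal D(Q)=\det(F)^2\det(\hat Z\hat Z^{\mathsf T}+Q)$. Let $J$ attain the maximum in $\varphi(u)$, and put $Q_1=uG_JG_J^{\mathsf T}$.

The number $\mathcal D(Q_1)$ is the sum of the squared maximal minors of $[F\hat Z,\sqrt uB_J]$. The columns of this matrix are independent, and its mean is $[I,\sqrt uB_J]$. By multilinearity and Jensen's inequality, $\mathbb E\mathcal D(Q_1)\ge e^{\varphi(u)}\ge1$.

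All entries of this matrix are bounded by a fixed power of $n$, so $\mathcal D(Q_1)\le e^{Cn\log n}$ for every outcome. Since $k^2\ge n^{4/3}$, we obtain
$$\mathbb E\big[\mathcal D(Q_1)\mathbf 1_{\mathcal E}\big]\ge\tfrac12e^{\varphi(u)}.\tag{19}$$

For an upper bound, put $\Xi=TB(\hat A-\bar A)$, $\Theta=\sqrt\lambda\,TF$ and $\Pi=I-T$. Then
$$\mathcal D(\lambda I)=e^{\varphi(w)}\det\big((T+\Xi)(T+\Xi)^{\mathsf T}+\Theta\Theta^{\mathsf T}\big).$$
We can write
$$[T+\Xi,\ \Theta]=[I+\Xi,\ \Theta,\ \Pi^{1/2}]\begin{pmatrix}I&0\\0&I\\-\Pi^{1/2}&0\end{pmatrix}.$$
The $n$ largest squared singular values of the last factor have product $\det(I+\Pi)\le2^k$. Therefore
$$\mathcal D(\lambda I)\le2^ke^{\varphi(w)}\det\big((I+\Xi)(I+\Xi)^{\mathsf T}+\Theta\Theta^{\mathsf T}+\Pi\big).$$
By (16) and (18), Lemma 5 applies with $\delta_l=w^2\|e_l^{\mathsf T}TB\|_2^2$. By (13), we have $\sum_l\delta_l\le18\varepsilon k\le k$ and $\operatorname{tr}(\Theta\Theta^{\mathsf T}+\Pi)\le2k$. Since $3e+\log2<9$,
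$$\mathbb E\,\mathcal D(\lambda I)\le e^{\varphi(w)+9k}.\tag{20}$$

**6. Determinants on the event $\mathcal E$.** Let $E$ be as in (T1). Let $y_1,\dots,y_l$, with $l\le k$, be multiples of columns of $[W,I_N]$. By (T1) and the arithmetic–geometric mean inequality,
$$\operatorname{vol}^2\big(P_{(GE)^\perp}G[y_1,\dots,y_l]\big)\le(\kappa/l)^l\prod_i\operatorname{dist}(y_i,E)^2.\tag{21}$$

Set $\sigma_l=\sum_{|S|=n-l}\operatorname{vol}^2(\hat Z_S)$, so that $\det(\hat Z\hat Z^{\mathsf T}+\lambda I)=\sum_l\sigma_l\lambda^l$. Expand $\det(\hat Z\hat Z^{\mathsf T}+Q_1)$ by Cauchy–Binet, and apply (21) with $E=\operatorname{span}W_S$ to each nonzero minor. Using (17) and $(k/l)^l\le e^k$, we find
$$\det(\hat Z\hat Z^{\mathsf T}+Q_1)\le\sum_{l\le k}\binom kl\Big(\frac{u\kappa}l\Big)^l\sigma_l\le e^{2k}\sum_{l\le k}\sigma_l\lambda^l.\tag{22}$$
In particular, $\mathcal D(Q_1)\le e^{2k}\mathcal D(\lambda I)$ on $\mathcal E$. Together with (19) and (20), this gives $e^{\varphi(u)}\le2e^{\varphi(w)+11k}$. For large $\Lambda$, case (a) is thus impossible.

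**7. Case (b).** Here $s\le7\Lambda k^2/n\le k$, so (T2) applies. We again work on $\mathcal E$.

Write $\hat Z=\bar Z+\Delta$ with $\bar Z=Z\operatorname{diag}(\rho)$ and $\|\Delta\|_F^2\le9n$. By (13), $\prod_i\rho_i^2\le2^n$. Hence Lemma 6(i) gives $\det(I+\bar Z^{\mathsf T}\bar Z)=\sum_S\operatorname{vol}^2(\bar Z_S)\le C^n$. By (2), for every $S$,
$$\operatorname{vol}^2(\hat Z_S)\le\det(I+\hat Z^{\mathsf T}\hat Z)\le2^n\det(I+\bar Z^{\mathsf T}\bar Z)\det(I+\Delta^{\mathsf T}\Delta)\le C^n .$$
Property (T2) is invariant under rescaling the columns of $W$. It follows that $\operatorname{vol}(\hat A_S)\le C^r$ whenever $|S|=r$.

Fix $l\le k$ and a set $S$ with $|S|=n-l$ and $\operatorname{vol}(\hat Z_S)>0$. Run SPA on the columns of $\hat A_S$. By Lemma 1(i), there is $S_0\subset S$ with $|S_0|<r$ such that all these columns are within distance $C$ of $\operatorname{span}\hat A_{S_0}$. For every $k$-subset $S_1$ of $S\setminus S_0$, inequality (21) with $E=\operatorname{span}W_{S\setminus S_1}$ yields
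$$\operatorname{vol}^2(\hat Z_S)\le(C\kappa/k)^k\operatorname{vol}^2(\hat Z_{S\setminus S_1}).$$

For each $S$ there are at least $(n/2k)^k$ choices of $S_1$. Each set $S\setminus S_1$ arises from at most $\binom{l+k}k\le4^k$ pairs $(S,S_1)$. Summing, we get
$$\sigma_l\le(C\kappa/n)^k\,\sigma_{l+k}.$$
In case (b), $u=\Lambda k/n$, so (17) says that $\kappa/n\le\lambda/\Lambda$. Substituting in (22),
$$\mathcal D(Q_1)\le(C/\Lambda)^k\,\mathcal D(\lambda I)\qquad\text{on }\mathcal E.$$
Now (19) and (20) give $e^{\varphi(u)}\le2(C/\Lambda)^ke^{\varphi(w)+9k}$. Since $\varphi(u)\ge\varphi(w)$, this is impossible for large $\Lambda$.

Both cases are excluded, so (12) is false. ∎

## Appendix C. Auxiliary lemmas

**Lemma 6.** *Assume (4), and let $n$ be large. Let $Z=GA$ have norm at most $\beta=n^{1/q}$ from $\ell_p^n$ to $X_G$, with $\|a_i\|_1\le\beta$ for all $i$. Then, with the notation (14):*

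*(i) $\operatorname{vol}(Z_S)\le C^n$ for all $S\subseteq[n]$;*

*(ii) $\sum_{j,i}\omega_{ji}t_{ji}^{1/(4q)}\le C$.*

*Proof.* (i) We may assume that the range $E$ of $Z_S$ has dimension $l=|S|\ge1$. We have $Z_SB_p^l\subseteq\beta P_EGB_1^N$. By Carathéodory's theorem, $P_EGB_1^N$ is covered by at most $2^N$ cross-polytopes, each generated by $l$ of the vectors $P_EGe_j$. Each of them has volume at most $6^l/l!$. Since $B_p^l$ contains a cube of side $2l^{-1/p}$,
$$\operatorname{vol}(Z_S)\le2^N\frac{(3\beta l^{1/p})^l}{l!}\le4^n\big(3e(n/l)^{1/q}\big)^l\le C^n .$$

(ii) For $t\ge1$, put
$$\tau_i=\{j:t_{ji}>t\},\qquad g(t)=\sum_i\sum_{j\in\tau_i}\omega_{ji}.$$
It suffices to show that $g(t)\le Ct^{-1/(2q)}$. We have $\sum_{j\in\tau_i}\mu_j\le1/t$, hence $|\tau_i|\le N/t$. In particular, we may assume that $t\le N$.

Let $S$ be a uniformly random subset of $[n]$ of size $r=\lfloor\sqrt t\rfloor$. Set $\xi=\sum_{i\in S}a_i$ and $\tau=\bigcup_{i\in S}\tau_i$. The triangle inequality in each coordinate gives
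$$\|\xi_\tau\|_1\ge\sum_{i\in S}\|(a_i)_{\tau_i}\|_1-2\sum_{i,i'\in S,\ i\ne i'}\|(a_{i'})_{\tau_i}\|_1 .$$
By the definition of $\mu$, we have $\sum_{i'\in[n]}\|(a_{i'})_{\tau_i}\|_1\le n\beta/t$ for each $i$. Consequently,
$$\mathbb E\|\xi_\tau\|_1\ge r\beta g(t)-2r^2\beta/t .$$

On the other hand, $\|G\xi\|_{X_G}\le\beta r^{1/p}$. So $\xi=\xi'+v$, where $\|\xi'\|_1\le\beta r^{1/p}$, $v\in\ker G$ and $\|v\|_1\le2r\beta$. By (4),
$$\|\xi_\tau\|_1\le\beta r^{1/p}+\sqrt{|\tau|}\,\|v\|_2\le\beta r^{1/p}+Cr\beta\sqrt{r/t}.$$
Comparing the two bounds and using $q>2$, we get
$$g(t)\le r^{-1/q}+C\sqrt{r/t}+2r/t\le Ct^{-1/(2q)}.\qquad∎$$

**Lemma 7.** *Let $B$ be any $n\times N$ matrix, let $\Lambda>1$, and define $\varphi$ as in step 3 of Section B.3. There are $0<w\le k/(\Lambda n)$ and $0\prec T\preceq I$ satisfying (16) and one of the alternatives (a), (b).*

*Proof.* Put $w_i=\Lambda^{-i}k/n$. As $\varphi\ge0$, there is a smallest $i\ge0$ with
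$$\varphi(w_i)-\varphi(w_{i+1})\le\tfrac k2\log\Lambda.$$
Take $w=w_{i+1}$. If $i=0$, then (b) holds. Otherwise, minimality gives $\varphi(\Lambda^2w)>\varphi(\Lambda w)+\frac k2\log\Lambda$, which implies (a).

Let $J$ attain $\varphi(w)$, and let $y_1,\dots,y_k$ be the columns of $B_J$. Set $T=(I+wB_JB_J^{\mathsf T})^{-1/2}$. Only the last assertion of (16) needs proof.

The function $z\mapsto\log\det(I+e^zB_JB_J^{\mathsf T})$ is convex. It increases by at most $\frac k2\log\Lambda$ between $\log w$ and $\log(\Lambda w)$. Its derivative at $\log w$, which equals $\sum_lw\|Ty_l\|_2^2$, is therefore at most $k/2$. So $w\|Ty_l\|_2^2\le1/2$ for some $l$.

Replacing $y_l$ by any column $b$ of $B$ multiplies the determinant by
$$(1-w\|Ty_l\|_2^2)(1+w\|Tb\|_2^2)+w^2\langle Ty_l,Tb\rangle^2 .$$
By maximality of $J$, this factor is at most $1$. Hence $w\|Tb\|_2^2\le1$. ∎
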